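\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}

\title[Non-uniqueness of the hydrodynamic limit of a BGK model]
{Non-uniqueness of the hydrodynamic limit of a BGK model among classical irrotational Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bU}{\mathbf U}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sfp}{\mathsf p}
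\newcommand{\sfq}{\mathsf q}
\newcommand{\sfr}{\mathsf r}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We show that the hydrodynamic limit of Bouchut's BGK model for barotropic gas dynamics is not determined by the limit of the initial data. For every dimension $d\ge2$ and every adiabatic exponent $\gamma\in(1,\frac{d+2}d]$, we construct a finite-energy initial state, singular at one point, from which the unforced barotropic Euler equations have a continuum of solutions. These solutions are irrotational, conserve energy, and are classical at all positive times. Each of them is the strong limit of BGK solutions whose initial data converge strongly to one and the same local equilibrium. The mechanism is a parametric resonance on the boundary of an expanding vacuum cavity.
\end{abstract}

\maketitle
\tableofcontents

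\section{Introduction}

Relaxation models of BGK type \cite{BGK54} link kinetic theory to gas dynamics. One hopes that their hydrodynamic limit yields the Euler equations, and also that it picks out the physical solution when these equations have several. In the present work we study the second question for the model introduced by Bouchut \cite{B99}:
\begin{equation}\label{BGK}
\pa_t f^\e+v\cdot\nabla_x f^\e=\frac1\e\left(M[f^\e]-f^\e\right),\qquad (x,v,t)\in\Omega\times\R^d\times\R_+,
\end{equation}
where $\Omega$ is $\T^d$ or $\R^d$. Here $M[f]=M_{\rho_f,u_f}$ with $(\rho_f,\rho_fu_f)=\int_{\R^d}(1,v)f\,dv$, and
\[
M_{\rho,u}=\begin{cases}
\mathbf 1_{|v-u|^d\le c_d\rho}&\text{for }\gamma=\frac{d+2}d,\\[2mm]
c_\gamma\left(\frac{2\gamma}{\gamma-1}\rho^{\gamma-1}-|v-u|^2\right)_+^{n/2}&\text{for }\gamma\in\left(1,\frac{d+2}d\right),
\end{cases}
\qquad n=\frac2{\gamma-1}-d.
\]
The constants $c_d$ and $c_\gamma$ are fixed by $\int M_{\rho,u}\,dv=\rho$. Then $\int v\otimes v\,M_{\rho,u}\,dv=\rho u\otimes u+p(\rho)\mathbb I$, where $p(\rho)=C_d\rho^\gamma$ for some $C_d>0$. The kinetic entropy is
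\[
H(f,v)=\frac{|v|^2}2f+\frac1{2c_\gamma^{2/n}}\frac{f^{1+2/n}}{1+2/n},
\]
where for $\gamma=\frac{d+2}d$ the second term is replaced by the constraint $0\le f\le1$. It satisfies
\[
\int_{\R^d}H(M_{\rho,u},v)\,dv=\eta(\rho,u):=\frac12\rho|u|^2+\frac{p(\rho)}{\gamma-1},\qquad
D_f:=\int_{\R^d}H(f,v)-H(M[f],v)\,dv\ge0 .
\]

Berthelin and Vasseur \cite{BV05} proved that solutions of \eqref{BGK} obeying the entropy inequality converge to a solution of the barotropic Euler equations, as long as the latter is smooth. Such kinetic solutions were constructed by Choi and Hwang \cite{CH}, and for all $\gamma$ by Koo and Song \cite{KS}. An analogous limit for a nonlinear Fokker--Planck equation is obtained in \cite{CK}. Beyond the smooth regime there are convergence results in one space dimension, for instance for a related vector-valued model \cite{BB02} and for Riemann solutions as limits of the Boltzmann equation \cite{CKK}.

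In several dimensions, convex integration shows that entropy solutions of the Euler equations are not unique \cite{DS10,CDK15}, even if they are continuous \cite{GK}. This makes it important to know whether a physical approximation restores uniqueness. A positive result for planar shocks and vanishing viscosity was recently obtained in \cite{CCVW}. On the other hand, the computations in \cite{E06,BJL} suggest that different approximations of some vortical data have different limits. For irrotational flows, Elling \cite{E15} conjectured uniqueness. Our purpose is to show that, in the finite-energy class in which \eqref{BGK} is solved, uniqueness fails even among irrotational, shock-free flows that are hydrodynamic limits.

\subsection{The barotropic Euler system}
Taking the first two moments of \eqref{BGK} and replacing $f^\e$ by $M_{\rho,u}$, one formally arrives at
\begin{equation}\label{Euler}
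\pa_t\rho+\nabla\cdot(\rho u)=0,\qquad \pa_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\nabla p(\rho)=0 .
\end{equation}
Let $h=\frac{\gamma C_d}{\gamma-1}\rho^{\gamma-1}$ be the enthalpy and $c=\sqrt{(\gamma-1)h}$ the sound speed. In the gas region $\{\rho>0\}$, the system becomes
\begin{equation}\label{Eulerh}
\pa_th+u\cdot\nabla h+(\gamma-1)h\nabla\cdot u=0,\qquad \pa_tu+u\cdot\nabla u+\nabla h=0 .
\end{equation}
By a \emph{$C^m$ solution} we mean a solution of \eqref{Eulerh} such that $(h,u)$ is $C^m$ in $(x,t)$ up to the boundary of the gas region, with $h=0$ and $\nabla h\neq0$ on that boundary. This is the physical vacuum condition. Such a solution satisfies \eqref{Euler} and the local energy equality in the sense of distributions on all of $\Omega$.

\subsection{Main result}
We write $\|f\|_{L^1_2}=\iint_{\Omega\times\R^d}(1+|v|^2)|f|\,dxdv$.

\begin{definition}\label{def}
A nonnegative $f\in L^\infty(0,T;L^1_2)$ is an entropy solution of \eqref{BGK} with initial datum $f_0$ if it solves the Cauchy problem in the sense of distributions and, for a.e. $t\in[0,T]$,
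\begin{equation}\label{ent}
\iint_{\Omega\times\R^d}H(f(t),v)\,dxdv+\frac1\e\int_0^t\!\!\int_\Omega D_f\,dxdt'\le\iint_{\Omega\times\R^d}H(f_0,v)\,dxdv .
\end{equation}
\end{definition}

\begin{theorem}\label{main}
Let $d\ge2$, $\gamma\in(1,\frac{d+2}d]$, $\Omega\in\{\T^d,\R^d\}$, and let $m\geq2$ be an integer. There exist $T>0$ and a state $(\rho_0,u_0)$ of finite mass and energy with the following properties. Near the origin, this state is radially symmetric, has positive density, and is $C^m$ except at $x=0$.
\begin{itemize}
\item[(a)] For each $A\in[0,1]$ there is an irrotational $C^m$ solution $(\rho^A,u^A)$ of \eqref{Euler} on $0<t\le T$ such that
\[
M_{\rho^A,u^A}\in C([0,T];L^1_2),\qquad (\rho^A,u^A)|_{t=0}=(\rho_0,u_0),\qquad \int_\Omega\eta(\rho^A,u^A)\,dx=\int_\Omega\eta(\rho_0,u_0)\,dx .
\]
If $A\neq A'$, the two solutions differ at every $t\in(0,T]$.
\item[(b)] For each $A\in[0,1]$ there are bounded, compactly supported local equilibria $f_0^{\e,A}$ with
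\[
\lim_{\e\to0}\|f_0^{\e,A}-M_{\rho_0,u_0}\|_{L^1_2}=0,\qquad \iint H(f_0^{\e,A},v)\,dxdv=\int_\Omega\eta(\rho_0,u_0)\,dx,
\]
such that any entropy solutions $f^{\e,A}$ of \eqref{BGK} with these data satisfy
\[
\lim_{\e\to0}\ \esssup_{0\le t\le T}\big\|f^{\e,A}(t)-M_{\rho^A(t),u^A(t)}\big\|_{L^1_2}=0 .
\]
\end{itemize}
\end{theorem}

\subsection{Remarks}
We add some comments on the statement.
\begin{itemize}
\item[(i)] Entropy solutions with the data in (b) exist on $\R^d$ for all $\gamma$ by \cite{KS}, and on $\T^d$ for $\gamma\in(1,\frac{d+4}{d+2}]\cup\{\frac{d+2}d\}$ by \cite{CH}. Our proof uses only Definition \ref{def}.
\item[(ii)] Letting $A$ alternate between two values as $\e\to0$, we get well-prepared, strongly convergent data for which the BGK solutions do not converge, even weakly. Taking $A$ random, we get data with a deterministic limit and solutions with a random limit.
\item[(iii)] The solutions satisfy $|\nabla u^A|\le C/t$. Thus the Lipschitz hypothesis in weak--strong uniqueness and in the relative entropy proof of \cite{BV05} cannot be relaxed to this bound. Since no energy is dissipated, no criterion based on dissipation distinguishes between them.
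\item[(iv)] The datum is unbounded: $h_0\simeq|x|^{-2\alpha}$ and $|u_0|\lesssim|x|^{-\alpha}$ near $0$, for some $\alpha\in(0,1)$. A vacuum cavity opens at $t=0$. We therefore do not settle the conjecture of \cite{E15} for bounded flows.
\item[(v)] As in \cite{BV05}, the kinetic data may depend on $\e$. We do not know whether convergence can fail for a kinetic datum independent of $\e$.
\end{itemize}

\subsection{Main difficulties and strategy of the proof}
We follow the principle of Jia and \v Sver\'ak \cite{JS} and Vishik \cite{V}: if a forward self-similar solution is unstable in the time $s=\log t$, then all solutions on its unstable manifold have the same initial datum. For incompressible fluids, the unstable profile has been sustained by an external force \cite{V,ABC} or found with computer assistance \cite{HWY}. Here we need an exact solution of the unforced equations, and we have no vorticity to make it unstable.

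We begin with a self-similar cavity of radius $t^\beta$, $\beta<1$. It is a time-reversed relative of the collapsing cavities of Hunter and Lazarus \cite{H60,L81}. To make it highly regular we place its sonic point near a degenerate node, a regime also used in \cite{MRRS}. The wall of the cavity decelerates, so it traps sound waves of high angular frequency, as a sloping beach traps edge waves. Guza and Davis \cite{GD} showed by a weakly nonlinear analysis that a wave incident on a beach amplifies resonant pairs of edge waves. We accordingly add a radial sound wave that is periodic in $s$, has frequency of order $\om\gg1$, and has relative amplitude $K/\om$ at the wall. The result is an exact, discretely self-similar solution. We construct it in characteristic coordinates, in the spirit of Carrier and Greenspan \cite{CG}.

In these coordinates the linearized equation is a wave equation with a time-periodic potential. As $\om\to\infty$ it reduces to a modulated harmonic oscillator, and we find a mode growing like $t^\lambda$ with $\lambda\simeq K$. We then build approximate solutions of high order, as in Grenier \cite{G00}. We correct them to exact ones by combining relative entropy with the free boundary theory of Ifrim and Tataru \cite{IT}. The same relative entropy inequality gives the hydrodynamic limit.

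\subsection{Organization of the paper}
The discretely self-similar flow is constructed in Section \ref{sec_base}, and its instability is proved in Section \ref{sec_inst}. Sections \ref{sec_a} and \ref{sec_b} contain the proofs of parts (a) and (b) of Theorem \ref{main}. The phase plane analysis is postponed to Appendix \ref{app}.

\section{A discretely self-similar flow with an expanding cavity}\label{sec_base}

Throughout the paper,
\[
\theta=\frac{\gamma-1}2\le\frac1d,\qquad \ell=\frac1\theta\ge2,\qquad \Gamma=1+d\theta,\qquad \Delta_\ell=\pa_z^2+\frac{\ell-1}z\pa_z .
\]
We fix a large even integer $m_1=m_1(d,\gamma,m)$, specified in Section \ref{ssec_cauchy}. For a radial flow we write $r=|x|$, denote the radial velocity by $u$, and set
\[
s=\log t,\quad y=\log\frac r{t^\beta},\quad (u,c)=\frac rt(U,\Sigma),\quad w=\beta-U,\quad R_\pm=U\pm\ell\Sigma .
\]
With $R=(R_+,R_-)$, the system \eqref{Eulerh} reads
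\begin{equation}\label{Riem}
\pa_sR_\pm+a_\pm\pa_yR_\pm=F_\pm(R),\qquad a_\pm=-w\pm\Sigma,\quad F_\pm=U-U^2-\ell\Sigma^2\mp\ell\Sigma(\Gamma U-1).
\end{equation}

\begin{lemma}\label{profile}
There exist $\beta\in(0,1)$ and a stationary solution $\bar R(y)$ of \eqref{Riem} on $y>0$, of class $C^{m_1+3}$ and with $\Sigma>0$, such that the following hold.
\begin{itemize}
\item[(i)] $(U,\Sigma^2)$ is smooth up to $y=0$, where $U=\beta$, $\Sigma=0$, and $(\Sigma^2)'=2b$ with $b:=\theta\beta(1-\beta)$.
\item[(ii)] $w>0$ for $y>0$. There is $y_*>0$ such that $a_+>0$ on $(0,y_*)$, $a_+<0$ on $(y_*,\infty)$, and $\pa_ya_+(y_*)<0$. Moreover, $\mu:=-\pa_{R_+}F_+(\bar R(y_*))\ge\frac12$.
\item[(iii)] $e^{y/\beta}(U,\Sigma)$ has a finite limit as $y\to\infty$, with positive second component. The number $\alpha=\frac1\beta-1$ satisfies $\alpha(\ell+2)<d$.
\end{itemize}
In addition, $|\bar R'(y_*)|$ can be made arbitrarily small while $\beta$ and $\bar R(y_*)$ converge to limits with $\Sigma>0$.
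\end{lemma}

We next introduce characteristic coordinates $(\sigma,z)$, in which $\pa_\pm:=\pa_\sigma\pm\pa_z$ are tangent to the sound rays $dr=(u\pm c)\,dt$. The radial Euler equations take the form
\begin{equation}\label{char}
\begin{aligned}
r_\sigma&=ut_\sigma+ct_z,&\qquad u_\sigma+\ell c_z&=-(d-1)\frac{cu}rt_z,\\
r_z&=ut_z+ct_\sigma,&\qquad u_z+\ell c_\sigma&=-(d-1)\frac{cu}rt_\sigma .
\end{aligned}
\end{equation}
The profile of Lemma \ref{profile} on $0\le y<y_*$ corresponds to
\begin{equation}\label{charbar}
s_\sigma=1,\quad s_z=\frac w\Sigma,\quad y_\sigma=0,\quad y_z=\frac{\Sigma^2-w^2}\Sigma,\qquad (s,y)|_{z=0}=(\sigma,0),\quad 0\le z<\infty .
\end{equation}
For this solution $s$, $y$, $U$, and $\Sigma/z$ are smooth even functions of $z$, and $\Sigma/z=b$ at $z=0$. The linearized equation will involve
\begin{equation}\label{coef}
T_\pm=\pa_\pm s,\qquad q=\Sigma^2T_+T_-,\qquad g=\Big(r^{d-1}\big(\tfrac cz\big)^{\ell-1}\Big)^{1/2},\qquad Q=\frac{\Delta_\ell g-g_{\sigma\sigma}}g .
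\end{equation}
Finally, let $J$ be the regular solution of $J''+\frac{\ell+1}\xi J'+J=0$ with $J(0)=1$.

\begin{proposition}\label{base}
Let $\nu>0$. There exist $\beta$ as in Lemma \ref{profile} and positive constants $z_1,y_2,\kappa,C$ with the following property. For every $K\ge1$ and $\om\ge\om_0(K)$, put $\delta=K/\om$ and $P=2\pi/(\nu\om)$. Then there is a radial $C^{m_1}$ solution of \eqref{Eulerh} on $\R^d\times(0,\infty)$, with gas region $\{y>y_c(s)\}$, such that $y_c$, $U$, and $\Sigma$ are $P$-periodic in $s$ and the following hold.
\begin{itemize}
\item[(i)] For $y\ge y_2$ we have $a_\pm<0$. In that region $r^\alpha(u,c)$ is a $C^{m_1}$ function of $(tr^{-1/\beta},\log r)$ up to $t=0$, periodic in $\log r$, with positive second component.
\item[(ii)] There is a periodic outgoing characteristic $y=y_f(s)<y_2$ such that the region $\mathcal C=\{y_c\le y<y_f\}$ has characteristic coordinates $(\sigma,z)\in\R\times[0,\infty)$. The functions $s-\sigma$, $y$, $U$, and $\Sigma/z>0$ are smooth, even in $z$, and $P$-periodic in $\sigma$. Moreover,
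\[
|s-\sigma-z|\le C,\qquad C^{-1}e^{-z}\le T_+T_-\le Ce^{-\kappa z}.
\]
For fixed $\om$, all derivatives of $s,y,U,\Sigma,\log T_\pm$ grow at most polynomially in $z$. The functions $q$ and $Q$ have bounded derivatives of all orders and tend to zero as $z\to\infty$.
\item[(iii)] We have
\begin{align}
q&=b^2z^2\left(1+2\delta J(\nu\om z)\cos(\nu\om\sigma)+O(\delta^2+z^2)\right)\quad\text{for }z\le z_1,\label{q1}\\
|\pa_\sigma q|&\le CK(1+\om z)^{-1/2}(1+z)^2q,\qquad |Q|\le CK\quad\text{for all }z .\label{q2}
\end{align}
\end{itemize}
\end{proposition}

\begin{proof}
We take a profile with $|\bar R'(y_*)|$ small, and then $y_1<y_*<y_2$ with $y_2-y_1$ small, as required in Steps 2 and 3. These choices do not depend on $K$ or $\om$. We choose $z_1$ so that $y(z_1)>y_1$ in \eqref{charbar}.

\medskip
$\bullet$ \emph{Step 1: the region $z\le z_1$.} We solve \eqref{char} as an evolution in $z$. Set
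\[
G=\log g,\qquad \sfp=(s_\sigma,G_\sigma),\qquad \sfq=(s_z,G_z),\qquad V=(U,\Sigma/z,\sfp,\sfq).
\]
By \eqref{char}, the first derivatives of $\log r$, $\log(c/z)$, $U$, and $\Sigma/z$ are polynomials in $(z,V)$. Write $\Box=\pa_z^2-\pa_\sigma^2$ and $[a,a']=a_za'_z-a_\sigma a'_\sigma$. Cross-differentiating the equations for $r$ and for $u$ gives
\[
c\,\Box t+(\ell+1)[c,t]+(d-1)\frac{cu}r[t,t]=0,\qquad
\ell\,\Box c=-(d-1)\Big(\frac{cu}r\Box t+\Big[\frac{cu}r,t\Big]\Big).
\]
Hence, modulo polynomials in $(z,V)$,
\[
\Box s\equiv-(\ell+1)\frac{s_z}z,\quad
\Big(\Box+\frac2z\pa_z\Big)\log\frac cz\equiv(d-1)\frac{Us_z}z,\quad
\Big(\Box+\frac2z\pa_z\Big)\log r\equiv-(\ell-1)\frac{Us_z}z .
\]
The last two singular terms cancel in the equation for $G$. We thus obtain
\begin{equation}\label{Fuchs}
\pa_z(U,\Sigma/z)=\mathsf F_1(z,V),\qquad \sfp_z=\sfq_\sigma,\qquad
\sfq_z=\sfp_\sigma-\frac1z\begin{pmatrix}\ell+1&0\\0&2\end{pmatrix}\sfq+\mathsf F_2(z,V),
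\end{equation}
where $\mathsf F_1$ and $\mathsf F_2$ are polynomials.

Conversely, let $W=(t,r,u,G)$. The system \eqref{char} and the definitions of $\sfp,\sfq$ have the form $W_z=\mathsf G_1$, $W_\sigma=\mathsf G_0$, with smooth functions $\mathsf G_i(z,W,\sfp,\sfq)$. The last two equations in \eqref{Fuchs} are exactly their compatibility conditions. If we solve \eqref{Fuchs} and $W_z=\mathsf G_1$, then
\[
\pa_z(W_\sigma-\mathsf G_0)=\pa_W\mathsf G_1\,(W_\sigma-\mathsf G_0).
\]
So \eqref{char} holds if $W_\sigma=\mathsf G_0$ at $z=0$. We ensure this by prescribing, at $z=0$,
\[
u=\beta e^{(\beta-1)\sigma},\quad \frac cz=be^{(\beta-1)\sigma},\quad t_\sigma=e^\sigma(1+\delta\cos\nu\om\sigma),\quad r_\sigma=ut_\sigma,\quad \sfq=0,
\]
with $t,r\to0$ as $\sigma\to-\infty$. The choice $\delta=0$ gives the solution $\bar V(z)$ of \eqref{charbar}.

We use the Banach algebra norm $\|\sum_jv_je^{ij\nu\om\sigma}\|=\sum_je^{|j|}|v_j|$. At $z=0$ we have $V-\bar V=O(\delta)$. More precisely,
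\[
(U,\Sigma/z,s_\sigma)=(\beta,b,1+\delta\cos\nu\om\sigma)+O(\delta/\om).
\]
Let $S(z,z')$, $0\le z'\le z$, be the propagator of \eqref{Fuchs} without $\mathsf F_1,\mathsf F_2$. It does not increase the Euclidean norm of any Fourier coefficient. On the $j$th mode of data with $\sfq=0$ at $z=0$, it acts on $\sfp$ through the Bessel functions $J(\xi)$ and $\xi^{-1}\sin\xi$ and their derivatives, at $\xi=j\nu\om z$. These are all $O((1+|\xi|)^{-1})$. Duhamel's formula and Gr\"onwall's lemma give a solution on $[0,z_1]$ for small $\delta$, with
\begin{equation}\label{Vest}
\|V-\bar V\|\le C\delta,\qquad \|(V-\bar V)(z)-S(z,0)(V-\bar V)(0)\|\le C\delta z .
\end{equation}
Let $V^\sharp$ be $V$ minus its mean in $\sigma$. Since $\|\mathsf F_i(z,V)^\sharp\|\le C\|V^\sharp\|$, we also have
\[
\|V^\sharp(z)\|\le C\delta(1+\om z)^{-1/2}+C\int_0^z\|V^\sharp\|\,dz' .
\]
As $\int_0^z(1+\om z')^{-1/2}dz'\le2z(1+\om z)^{-1/2}$, it follows that
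\begin{equation}\label{Vsig}
|\pa_\sigma V|\le C\om\|V^\sharp\|\le CK(1+\om z)^{-1/2}.
\end{equation}

With $(b_1,b_2)=(\ell+1,2)$, the equation for $\sfq$ gives
\[
\sfq_i(z)=z\int_0^1\tau^{b_i}(\sfp_\sigma+\mathsf F_2)_i(\tau z)\,d\tau .
\]
We solve in the same way for $z<0$. This formula shows by induction that $V$ is smooth across $z=0$. By uniqueness, $\sfq$ is odd and the other components are even. The formula also gives $|G_z/z|\le CK$. Since $Q\equiv(\ell-3)G_z/z$ and $q=\Sigma^2(s_\sigma^2-s_z^2)$, the estimates \eqref{Vest} and \eqref{Vsig} prove (iii) for $z\le z_1$.

We have $t_\sigma>0$, and $dr/d(z^2)=\frac c{2z}(t_\sigma^2-t_z^2)/t_\sigma>0$ along the level curves of $t$. Smooth even functions of $z$ are smooth functions of $z^2$. Therefore we have obtained a smooth Euler flow with a physical vacuum boundary at $z=0$. On the line $y=y_1$ it satisfies $\|R-\bar R\|_{C^1}\le C\delta$.

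\medskip
$\bullet$ \emph{Step 2: the region $y\ge y_1$.} On the strip $y_1\le y\le y_2$ we look for $\sfr=R-\bar R$, with $\sfr_\pm$ given on $y=y_1$ by Step 1 and $\sfr_+=0$ on $y=y_2$. We write \eqref{Riem} as
\[
(\pa_s+a_+\pa_y+\mu)\sfr_+=\Phi_+(y,\sfr),\qquad(\pa_y+a_-^{-1}\pa_s)\sfr_-=\Phi_-(y,\sfr),\qquad\Phi_\pm(y,0)=0 .
\]
For $\sfr$ in a small $C^1$ ball, $\pa_\sfr\Phi_\pm$ and $a_-^{-1}$ are bounded. By our choice of the profile and of the strip, $\pa_{\sfr_+}\Phi_+$ and $\nabla_{s,y}a_+$ are as small as we wish.

We iterate, evaluating $a_\pm$ and $\Phi_\pm$ at the previous iterate. The second equation is integrated in $y$ from $y_1$. The first is integrated along its backward characteristics, which either leave through one of the two sides or stay in the strip forever. The damping $\mu\ge\frac12$ is much larger than $m_1+1$ times the rate at which they separate. Hence the bounded solution is unique, periodic, and $C^{m_1+1}$.

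For $j\le m_1+1$, put $n_j=\sup|\nabla^j\sfr_+|+L\sup|\pa_s^j\sfr_-|$. The other derivatives of order $j$ of $\sfr_-$, and those of $\sfr_+$ on the two sides, are read off from the equations. Differentiate $j$ times, take $L$ large, and then take $y_2-y_1\ll1/L$. This gives
\[
n_j^{\rm new}\le\tfrac12n_j^{\rm old}+C_j,
\]
where $C_j$ depends only on the $C^j$ norm of the boundary data and on the bounds of lower order. In particular $C_0,C_1=O(\delta)$. Thus the iterates are $O(\delta)$ in $C^1$ and bounded in $C^{m_1+1}$. The estimate with $j=0$, applied to differences, shows that they converge uniformly. The limit is a periodic $C^{m_1}$ solution. It agrees with that of Step 1 on their common domain, by uniqueness for the Cauchy problem on $y=y_1$.

For $y\ge y_2$ we use $\zeta=tr^{-1/\beta}=e^{-y/\beta}$, $\varrho=\log r$, and $\widetilde R=R/\zeta$. Then \eqref{Riem} becomes
\[
-\frac{a_\pm}\beta\pa_\zeta\widetilde R_\pm+\frac{U\pm\Sigma}\zeta\pa_\varrho\widetilde R_\pm=\text{a quadratic form in }\widetilde R .
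\]
Near the profile this is a regular hyperbolic system with time variable $\zeta\in[0,e^{-y_2/\beta}]$, by Lemma \ref{profile} (ii) and (iii). Its Cauchy data on $y=y_2$ are periodic and $O(\delta)$-close in $C^1$ to those of the profile. For small $\delta$ the solution therefore exists down to $\zeta=0$, stays $C^1$-close to the profile, and is $C^{m_1}$. This proves (i).

\medskip
$\bullet$ \emph{Step 3: the region $z\ge z_1$.} In the strip $\pa_ya_+$ is negative, and $a_+$ has opposite signs on the two sides. Hence all outgoing characteristics converge to a unique periodic one, $y=y_f(s)$. We extend $\sigma-z$ as a constant along outgoing characteristics, and $\sigma+z$ as a constant along incoming ones. This parametrizes the rest of $\mathcal C$ by $z\geq z_1$. Incoming characteristics cross the strip in bounded time, so $s-\sigma-z$ is bounded.

Let $R'=\pa_yR$. From $\pa_\pm=T_\pm(\pa_s+a_\pm\pa_y)$, the identity $\pa_+\pa_-=\pa_-\pa_+$, and \eqref{Riem}, we get
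\begin{equation}\label{null}
\begin{gathered}
\pa_\pm R_\pm=T_\pm F_\pm,\qquad \pa_\pm\log(\Sigma T_\mp)=T_\pm\nabla a_\pm\cdot R',\\
\pa_\pm R'_\pm=T_\pm\left(\nabla F_\pm\cdot R'-(\nabla a_\pm\cdot R')R'_\pm\right).
\end{gathered}
\end{equation}
The second equation gives $1\le T_+\le3$ and $C^{-1}e^{-z}\le T_-\le Ce^{-\kappa z}$. Set $\mathbf a=(R_+,R_+')$, $\mathbf b=(R_-,R_-',\Sigma T_+)$, and $\mathbf l=\log(\Sigma T_-)$. Then \eqref{null} is a semilinear system
\[
\pa_+\mathbf a=\mathcal G_1(\mathbf a,\mathbf b),\qquad\pa_+\mathbf l=\mathcal G_2(\mathbf a,\mathbf b),\qquad\pa_-\mathbf b=e^{\mathbf l}\mathcal G_3(\mathbf a,\mathbf b).
\]
Its data on $z=z_1$ are smooth, so its solution is smooth. Since $F_+$ and $R'$ are small in the strip, $\pa_{\mathbf a}\mathcal G_1$ is close to $-\mu T_+\mathbb I$.

Let $\mathbf a_j(z)=\sup_\sigma|\pa_\sigma^j\mathbf a|$, and define $\mathbf b_j$, $\mathbf l_j$ likewise. Then
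\[
\mathbf a_1'\le-\tfrac14\mathbf a_1+C\mathbf b_1,\qquad\mathbf l_1'\le C(\mathbf a_1+\mathbf b_1),\qquad\mathbf b_1'\le Ce^{-\kappa z}(\mathbf a_1+\mathbf b_1+\mathbf l_1).
\]
Gr\"onwall's lemma for $\sup_{[z_1,z]}\mathbf b_1$, together with \eqref{Vsig} at $z=z_1$, yields
\[
\mathbf a_1+\mathbf b_1+\frac{\mathbf l_1}{1+z}\le CK\om^{-1/2}.
\]
This proves the first bound in \eqref{q2}. For $j\ge2$ the same three inequalities hold with additional source terms. By induction these are $O(1)$, $O(1)$, and $O(e^{-\kappa z}(1+z)^j)$, with constants depending on $\om$. So $\mathbf a_j$, $\mathbf b_j$, and $\mathbf l_j/(1+z)$ are bounded. Derivatives in $z$ are recovered from \eqref{null}.

Finally, let $\tilde g=z^{(\ell-1)/2}g$. Then
\[
Q=-\frac{\pa_+\pa_-\tilde g}{\tilde g}-\frac{(\ell-1)(\ell-3)}{4z^2}.
\]
Here $\pa_-\log\tilde g$ is $T_-$ times a smooth function of $(R,R'_+)$. By \eqref{null}, the first term in $Q$ is therefore $T_+T_-$ times a smooth function of $(R,R')$. The assertions on $Q$ follow.
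\end{proof}

\section{Linear instability of the discretely self-similar flow}\label{sec_inst}

For $u=\nabla\phi$ and $h=-\pa_t\phi-\frac12|\nabla\phi|^2$, the system \eqref{Eulerh} reduces to
\[
\mathcal N(\phi):=\pa_th+\nabla\phi\cdot\nabla h+(\gamma-1)h\Delta\phi=0,
\]
where $\mathcal N$ is a cubic polynomial in the derivatives of $\phi$. Let $\bar\phi$ be the potential of the flow of Proposition \ref{base}. Since $\mathcal N=c^2\rho^{-1}(\pa_t\rho+\nabla\cdot(\rho\nabla\phi))$, the linearized equation is the Euler--Lagrange equation of
\[
\iint\frac\rho{c^2}\left((\pa_t\psi+u\cdot\nabla\psi)^2-c^2|\nabla\psi|^2\right)dxdt .
\]
In $\mathcal C$ we have
\[
drdt=ct^2T_+T_-\,d\sigma dz,\qquad (\psi_t+u\psi_r)^2-c^2\psi_r^2=\frac{\psi_\sigma^2-\psi_z^2}{t^2T_+T_-},
\]
and $\rho r^{d-1}/c$ is a constant multiple of $g^2z^{\ell-1}$. Therefore
\begin{equation}\label{lin}
-t^2T_+T_-\,\mathcal N'(\bar\phi)\psi=g^{-1}\left(\pa_\sigma^2-\Delta_\ell-q\Delta_{\mathbb S^{d-1}}+Q\right)(g\psi).
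\end{equation}
We insert $g\psi=e^{\Lambda\sigma}X(\sigma,z)Y(\vartheta)$, where $X$ is $P$-periodic in $\sigma$ and $Y$ is a spherical harmonic of degree $k$. This leads to the operator
\[
\mathcal P_k(\Lambda)=(\pa_\sigma+\Lambda)^2-\Delta_\ell+k(k+d-2)q+Q .
\]
For $a\ge0$, let $L^2_a$ be the space of $P$-periodic functions with $e^{-az}X\in L^2(z^{\ell-1}dzd\sigma)$. Let $\cS_a$ be the space of smooth $P$-periodic functions, even in $z$, all of whose derivatives are $O(e^{a|z|})$. We take the Friedrichs realization of $\Delta_\ell$ at $z=0$.

\begin{lemma}\label{Fred}
Fix $\om$, $k$, and $a\ge0$. On $L^2_a$, the operator $\mathcal P_k(\Lambda)$ has an inverse that is meromorphic in $\re\Lambda>a$. At each pole, $\mathcal P_k(\Lambda)$ has a nonzero null vector in $\cS_a$. If $F\in\cS_{a'}$ with $a'<a$, then all Laurent coefficients of $\mathcal P_k(\Lambda)^{-1}F$ belong to $\cS_a$.
\end{lemma}

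\begin{proof}
For $F\in L^2_0$, we solve $((\pa_\sigma+\Lambda)^2-\Delta_\ell)X=F$ by Fourier series in $\sigma$. Multiplying by $e^{-2az}\overline{(\pa_\sigma+\Lambda)X}$ gives, in the norm of $L^2_a$,
\[
(\re\Lambda-a)\left(\|(\pa_\sigma+\Lambda)X\|^2+\|X_z\|^2\right)\le\|F\|\,\|(\pa_\sigma+\Lambda)X\| .
\]
Also $\re\Lambda\,\|X\|\le\|(\pa_\sigma+\Lambda)X\|$. So the free resolvent extends holomorphically to $L^2_a$, gains one derivative, and tends to zero as $\re\Lambda\to\infty$. The potential is bounded and vanishes at infinity, hence its product with the free resolvent is compact. The analytic Fredholm theorem now applies.

The free resolvent commutes with $\pa_\sigma$. By induction, solutions and null vectors therefore have all their $\sigma$-derivatives in $L^2_a$. Smoothness, evenness, and the bounds on $z$-derivatives follow from the equation and the identity $X_z=z^{1-\ell}\int_0^z\zeta^{\ell-1}\Delta_\ell X\,d\zeta$. These bounds are locally uniform in $\Lambda$ away from the poles, so they pass to the Laurent coefficients.
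\end{proof}

\subsection{Choice of the frequency}
The operator $-\Delta_\ell+\xi^2$ on $L^2(\xi^{\ell-1}d\xi)$ has the eigenvalues $\nu_j^2=\ell+4j$, $j\ge0$. Its normalized eigenfunctions $e_j$ are positive multiples of $L_j^{(\ell/2-1)}(\xi^2)e^{-\xi^2/2}$, where $L_j^{(a)}$ are the Laguerre polynomials.

\begin{lemma}\label{freq}
There is $j_0\ge1$ such that $\nu:=\nu_0+\nu_{j_0}$ satisfies
\begin{gather}
(\nu_0+j\nu)^2\notin\{\nu_0^2,\nu_1^2,\dots\}\quad\text{for all }j\in\mathbb Z\setminus\{0,-1\},\label{nonres}\\
\mathsf g:=\int_0^\infty\xi^2J(\nu\xi)e_0e_{j_0}\,\xi^{\ell-1}d\xi>0 .\label{coupling}
\end{gather}
\end{lemma}

\begin{proof}
Choose $j_0$ so that $\nu_0\nu_{j_0}=\sqrt{\ell(\ell+4j_0)}\notin\mathbb Q(\ell)$. If $\ell$ is transcendental, $j_0=1$ works. If $\ell$ is algebraic, we use Hilbert's irreducibility theorem \cite[Chapter 9]{Lang}: over the number field $\mathbb Q(\ell)$, the irreducible polynomial $X^2-\ell(\ell+4\tau)$ remains irreducible for infinitely many positive integers $\tau$. For $j\ne0,-1$, the number
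\[
(\nu_0+j\nu)^2=(j+1)^2\nu_0^2+j^2\nu_{j_0}^2+2j(j+1)\nu_0\nu_{j_0}
\]
then lies outside $\mathbb Q(\ell)$. This proves \eqref{nonres}.

Next let $a=\ell/2$ and $\tau=\nu^2/4$. We use the classical identities
\[
J(\nu\xi)=e^{-\tau}\sum_{j\ge0}\frac{\tau^jL_j^{(a)}(\xi^2)}{(a+1)\cdots(a+j)},\qquad L_{j_0}^{(a-1)}=L_{j_0}^{(a)}-L_{j_0-1}^{(a)} .
\]
By orthogonality of the $L_j^{(a)}$, the number $\mathsf g$ is a positive multiple of $\tau^{j_0}/j_0!-\tau^{j_0-1}/(j_0-1)!$. This is positive because $\tau>\nu_{j_0}^2/4>j_0$.
\end{proof}

From now on we use this $\nu$ in Proposition \ref{base}. We tie $\om$ to the degree $k$ by
\[
\om^4=b^2k(k+d-2).
\]

\subsection{The growing mode}

\begin{proposition}\label{inst}
Let $\lambda_*=K\mathsf g/(2\sqrt{\nu_0\nu_{j_0}})$. If $K$ is large enough and $k\ge k_0(K)$, then there are $\lambda\in\mathbb C$ with $|\lambda-\lambda_*|\le\lambda_*/2$ and a nonzero $X\in\cS_0$ such that $\mathcal P_k(\lambda+i\om\nu_0)X=0$.
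\end{proposition}

\begin{proof}
Set $\tau=\om\sigma$, $\xi=\om z$, and $\sD=\pa_\tau+i\nu_0+\lambda/\om$. Then
\[
\mathcal P:=\om^{-2}\mathcal P_k(\lambda+i\om\nu_0)=\sD^2-\Delta_\ell+\cV+\om^{-2}Q,\qquad \cV=\om^2q/b^2,
\]
where $\Delta_\ell$ now acts in $\xi$. Norms and scalar products refer to $\xi^{\ell-1}d\xi$ and to the mean in $\tau$. By \eqref{q1}, for fixed $K$ and $\xi\le\om z_1$,
\begin{equation}\label{Vexp}
\cV=\xi^2+\frac{2K}\om\xi^2J(\nu\xi)\cos\nu\tau+O\big(\om^{-2}(1+\xi)^4\big),\qquad\cV\ge\xi^2/C .
\end{equation}
Let $\om\to\infty$ along a sequence, and let $\lambda=\lambda_\om$ converge on the circle $|\lambda-\lambda_*|=\lambda_*/2$. Consider solutions of
\begin{equation}\label{res}
\om\mathcal PX_\om=\mathsf a_\om e_0,\qquad\mathsf a_\om\to\mathsf a,
\end{equation}
for which $\sE_\om:=\|\sD X_\om\|^2+\|\pa_\xi X_\om\|^2+\langle\cV X_\om,X_\om\rangle$ is bounded. Note that
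\begin{equation}\label{L2}
\|X_\om\|\le\frac\om{\re\lambda}\|\sD X_\om\| .
\end{equation}

\medskip
$\bullet$ \emph{The limit system.} By \eqref{Vexp}, the $X_\om$ are bounded in $H^1$ on $\{\xi\le\om z_1\}$. Any weak limit $X$ lies in the form domain of the oscillator and solves $((\pa_\tau+i\nu_0)^2-\Delta_\ell+\xi^2)X=0$. By \eqref{nonres},
\[
X=A_1e_0+A_2e^{-i\nu\tau}e_{j_0}.
\]
We test \eqref{res} with $e_0$ and with $e^{-i\nu\tau}e_{j_0}$. The terms of order $\om$ cancel. The region $\xi\ge\om z_1$ is negligible by \eqref{L2} and the Gaussian decay of the $e_j$. Using \eqref{Vexp}, we find in the limit
\begin{equation}\label{2x2}
2i\nu_0\lambda A_1+K\mathsf gA_2=\mathsf a,\qquad K\mathsf gA_1-2i\nu_{j_0}\lambda A_2=0 .
\end{equation}
The determinant of this system is $4\nu_0\nu_{j_0}(\lambda^2-\lambda_*^2)$, which does not vanish on the circle.

\medskip
$\bullet$ \emph{If $\mathsf a=0$, then $\sE_\om\to0$.} Testing \eqref{res} with $\sD X_\om$ gives
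\[
\re\lambda\;\sE_\om=\tfrac12\langle(\pa_\sigma\cV)X_\om,X_\om\rangle-\om^{-1}\re\langle QX_\om,\sD X_\om\rangle+\re\langle\mathsf a_\om e_0,\sD X_\om\rangle .
\]
The last term tends to zero. By \eqref{q2} and \eqref{L2}, the middle term is at most $CK(\re\lambda)^{-1}\sE_\om\le C'\sE_\om$, with $C'$ independent of $K$. We fix $K$ so that $\lambda_*/2\ge C'+1$.

We split the first term into three regions. On $\xi\le L$ it tends to zero by \eqref{q2} and Rellich's theorem, since \eqref{2x2} gives $X=0$. On $L\le\xi\le\om\log^2\om$ it is at most $CK(L^{-1/2}+o(1))\sE_\om$, again by \eqref{q2}. On $z\ge\log^2\om$ we have $|\pa_\sigma\cV|\le\om^{-3}$ because $q\le Ce^{-\kappa z}$, so this part tends to zero by \eqref{L2}. As $L$ is arbitrary, $\sE_\om\to0$.

\medskip
$\bullet$ \emph{Conclusion.} Suppose that the proposition fails along a sequence $k\to\infty$. By Lemma \ref{Fred}, the solution $X_\om(\lambda)$ of \eqref{res} with $\mathsf a_\om=1$ is then holomorphic on the closed disc $|\lambda-\lambda_*|\le\lambda_*/2$. Its energy $\sE_\om$ is bounded on the circle, uniformly in $\om$. Otherwise, dividing by $\sE_\om^{1/2}$ would contradict the previous step. By \eqref{2x2},
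\[
\langle X_\om(\lambda),e_0\rangle\to\frac\lambda{2i\nu_0(\lambda^2-\lambda_*^2)}
\]
boundedly on the circle. The left side has contour integral zero and the right side does not. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}: the Euler solutions}\label{sec_a}

We first transfer the flow of Proposition \ref{base} to $\Omega$, taking $\T^d=(\R/\mathbb Z)^d$. We modify its initial datum radially in $|x|\ge\frac14$. On $\T^d$ we make it a constant state of positive density at rest for $|x|\ge\frac13$. On $\R^d$ we let it end with a physical vacuum boundary at $|x|=\frac13$. This defines $(\rho_0,u_0)$. By local existence \cite{Majda,IT} and finite speed of propagation, there is a $C^m$ solution for short positive times that agrees with the flow of Proposition \ref{base} in $|x|\le\frac18$. We call it the \emph{base flow}. Proposition \ref{base} (i) and Lemma \ref{profile} (iii) show that its energy is finite.

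\subsection{Relative entropy inequality}
We compare with Lipschitz pairs $(\bar h,\bar u)$ defined on all of $\Omega$, with $\bar h$ negative in the vacuum. Let $\bar\rho$ be the density with enthalpy $\bar h_+$, and write $\bar h_-=\max(-\bar h,0)$. Define
\[
\cE=\int_\Omega\frac12\rho|u-\bar u|^2+\Pi\,dx,\qquad\Pi=\frac{p(\rho)}{\gamma-1}-\bar h\rho+p(\bar\rho).
\]
Then
\[
\Pi=\frac{p(\rho)-p(\bar\rho)-p'(\bar\rho)(\rho-\bar\rho)}{\gamma-1}+\rho\bar h_-,
\]
and both terms are nonnegative. Let $\mathsf e_1$ and $\mathsf e_2$ be the left sides of \eqref{Eulerh} evaluated at $(\bar h,\bar u)$. We call $(\bar h,\bar u)$ a \emph{reference flow} with constant $L$ and defect $\epsilon(t)$ if
\begin{equation}\label{ref}
|\nabla\bar u|\le\frac Lt,\qquad|\mathsf e_1|\le\frac Lt\bar h_-+\epsilon(t),\qquad|\mathsf e_2|\le\frac Lt\bar h_-^{1/2}.
\end{equation}

\begin{lemma}\label{rel}
Let $(\rho,u)$ have bounded mass and energy, and solve \eqref{Euler} with an additional integrable stress $\mathbb S$ in the momentum flux. For any reference flow,
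\[
\frac d{dt}\Big(\cE-\int_\Omega\eta(\rho,u)\,dx\Big)\le\frac{CL}t\Big(\cE+\int_\Omega|\mathbb S|\,dx\Big)+\epsilon(t)\int_\Omega(\rho+\bar\rho)\,dx,\qquad C=C(d,\gamma).
\]
\end{lemma}

\begin{proof}
Test the mass equation with $\frac12|\bar u|^2-\bar h$ and the momentum equation with $-\bar u$. Using $dp(\bar\rho)=\bar\rho\,d\bar h$ and $(\gamma-1)\bar h\bar\rho=\gamma p(\bar\rho)$, we find that the left side equals
\[
\int_\Omega\rho(\bar u-u)\cdot\mathsf e_2+(\bar\rho-\rho)\mathsf e_1-\big(\rho(u-\bar u)\otimes(u-\bar u)+\mathbb S\big):\nabla\bar u-(\gamma-1)\Pi\,\nabla\cdot\bar u\,dx .
\]
The claim follows from \eqref{ref}, $\rho\bar h_-\le\Pi$, and $\bar\rho\bar h_-=0$.
\end{proof}

\subsection{Approximate solutions}
We expand
\[
t^{3-2\beta}\mathcal N(\bar\phi+t^{2\beta-1}\Psi)=\mathcal L\Psi+\mathcal N_2(\Psi,\Psi)+\mathcal N_3(\Psi,\Psi,\Psi).
\]
These operators are of second order and rotation invariant. Apart from angular derivatives, they are built from
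\begin{equation}\label{vf}
\pa_y=\frac{s_\sigma\pa_z-s_z\pa_\sigma}{\Sigma T_+T_-},\qquad\pa_s-w\pa_y=\frac{s_\sigma\pa_\sigma-s_z\pa_z}{T_+T_-}.
\end{equation}
By Proposition \ref{base} (ii), the vector fields \eqref{vf} map $\cS_a$ into $\cS_{a+2}$. Moreover, $gt^{2\beta-1}=e^{\beta_1\sigma}g_1$ with $g_1^{\pm1}\in\cS_{a_1}$. The numbers $|\beta_1|$ and $a_1$ are bounded independently of $K$ and $\om$.

By \eqref{lin} and Proposition \ref{inst}, the equation $\mathcal L\Psi_1=0$ thus has a solution
\begin{equation}\label{Psi1}
\Psi_1=\re\big(e^{\Lambda\sigma}X(\sigma,z)\big)Y(\vartheta),\qquad 0\ne X\in\cS_{a_1},\qquad\re\Lambda\ge\lambda_*/2-\beta_1,
\end{equation}
with a real, nonconstant spherical harmonic $Y$. From now on we write $\lambda=\re\Lambda$.

Let $\cY_j(a)$ be the space of real finite sums of terms $\sigma^ie^{\Lambda'\sigma}X'Y'$, where $i\ge0$ is an integer, $\re\Lambda'=j\lambda$, $X'\in\cS_a$, and $Y'$ is a spherical harmonic. There is $a_0\ge a_1$, independent of $K$ and $\om$, with the following two properties.
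\begin{itemize}
\item If the arguments of $\mathcal N_2$ or $\mathcal N_3$ lie in spaces $\cY_{j_i}(a^{(i)})$, then its value lies in $\cY_{\sum j_i}(a_0+\sum a^{(i)})$.
\item If $F\in\cY_j(a)$ and $a+a_0<j\lambda$, then $\mathcal L\Psi=F$ has a solution in $\cY_j(a+a_0)$.
\end{itemize}
The first follows from \eqref{vf}. The second follows from \eqref{lin} and Lemma \ref{Fred}, because
\[
\operatorname*{Res}_{\Lambda''=\Lambda'}\frac{i!\,e^{\Lambda''\sigma}}{(\Lambda''-\Lambda')^{i+1}}\mathcal P_{k'}(\Lambda'')^{-1}X'
\]
solves the wave equation of degree $k'$ with source $\sigma^ie^{\Lambda'\sigma}X'$.

We now fix $K$, and then $\om$, so large that $\lambda\ge3a_0+2m_1+6$. From here on, constants may depend on both. We insert $\Psi=\sum_jA^j\Psi_j$ into the equation and compare powers of $A$. By induction we obtain $\Psi_j\in\cY_j((3j-2)a_0)$ for all $j$. Since $\sigma=s-z+O(1)$,
\begin{equation}\label{Psij}
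|\nabla^i_{s,y,\vartheta}\Psi_j|\le C_je^{j(\lambda-1)\sigma+(3ja_0+2i)z}\le C_jt^{j(\lambda-1)}e^{-z},\qquad i\le m_1+2,\quad t\le1 .
\end{equation}
Hence the extension of $\Psi_j$ by zero to $y\ge y_f(s)$ is $C^{m_1+2}$.

The functions $\bar\phi$ and $\Psi_j$ are smooth in $(\sigma,z^2,\vartheta)$, and therefore in $(s,y,\vartheta)$, up to the wall $y=y_c$. We extend them smoothly, with the same bounds, to a thin collar inside the cavity. For an integer $N\ge2$ put
\[
\phi^N=\bar\phi+t^{2\beta-1}\sum_{j=1}^NA^j\Psi_j,
\]
and let $(h^N,u^N)$ be the corresponding enthalpy and velocity. For $y\ge y_f$ we take $(h^N,u^N)$ to be the base flow.

We claim that for small $t$ this extends to a reference flow with defect $C_Nt^N$. We have $\mathsf e_2=0$ by definition. In the gas region of the base flow, $|\mathsf e_1|\le C_Nt^N$ by \eqref{Psij}. The equations for $\bar\phi$ and the $\Psi_j$ hold to infinite order on $y=y_c$. So in the collar there is an additional error $O(t^{2\beta-3}|y-y_c|^{N+3})$. By the physical vacuum condition, $|y-y_c|\le C_N(t^{2-2\beta}h^N_-+t)$ there. This gives \eqref{ref} in the collar.

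In the inner half of the collar, $h^N\le-t^{2\beta-2}/C$. There we cut off to the state $(-t^{2\beta-2},0)$, which we keep in the rest of the cavity, and \eqref{ref} still holds. If $\Omega=\R^d$, we treat the outer boundary in the same way, starting from a $C^2$ extension.

\subsection{Cauchy estimates}\label{ssec_cauchy}
We use the following consequence of \cite[Theorems 1--4]{IT}. For an even integer $m_1$, the weighted Sobolev norm $\mathcal H^{m_1}$ of $(h,u)$ on the gas region is equivalent to
\[
\sum_{i\le m_1}\big\|h^{\frac{m_1}2+\frac{2-\gamma}{2(\gamma-1)}}\nabla^ih\big\|_{L^2}+\big\|h^{\frac{m_1}2+\frac1{2(\gamma-1)}}\nabla^iu\big\|_{L^2}.
\]

\begin{theorem}[Ifrim--Tataru]\label{ITthm}
Let $m_1>d+2+\frac1{\gamma-1}$ be even. Data in $\mathcal H^{m_1}$ with a bounded gas region and a physical vacuum boundary generate a unique local solution of \eqref{Eulerh}. Suppose that, on a time interval of length at most one, the boundary does not touch itself, and that the diameter, $\|(h,u)\|_{C^2}$, and $1/\inf(h+|\nabla h|)$ stay below $L$. Then the solution can be continued, and its $\mathcal H^{m_1}$ norm is at most $C(L)$ times the initial one.
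\end{theorem}

The continuation criterion and energy estimates of \cite{IT} involve weaker control norms, which are dominated by the $C^2$ norm. We take $m_1$ as in Theorem \ref{ITthm} and so large that $\mathcal H^{m_1}\subset C^{m+1}$. This is possible by the Hardy and Sobolev inequalities.

Let $R_0=e^{y_2}$. Consider a state at time $t$ that equals the base flow for $|x|\ge R_0t^\beta$. We rescale it, dividing $x$, $u$, and $h$ by $t^\beta$, $t^{\beta-1}$, and $t^{2\beta-2}$. Suppose that the rescaled cavity is $\{r\le\mathsf a(\vartheta)\}$, and put
\[
\bU(t)=\Big(\mathsf a(\vartheta),\ (h,u)\big((\mathsf a(\vartheta)+r')\vartheta\big)\Big),\qquad(r',\vartheta)\in[0,R_0]\times\mathbb S^{d-1}.
\]
We call the state \emph{admissible} if $\bU(t)$ is within a small fixed distance in $C^2$ of its value for the base flow. We denote by $\sH(t)$ one plus the rescaled $\mathcal H^{m_1}$ norm on $|x|\le2R_0$.

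\begin{lemma}\label{local}
There are $C_1,\kappa_1>0$ such that the following hold for small times.
\begin{itemize}
\item[(i)] A solution with $\sH(t_0)<\infty$ can be continued as long as it is admissible. It remains equal to the base flow for $|x|\ge R_0t^\beta$, and $\sH(t)\le C_1(t/t_0)^{C_1}\sH(t_0)$.
\item[(ii)] An admissible solution extends to a reference flow with constant $C_1$ and defect zero.
\item[(iii)] Two admissible states at time $t$ with relative entropy $\cE$ satisfy
\[
\|\bU-\bU'\|_{C^m}\le C_1t^{-C_1}(\sH+\sH')^{C_1}\cE^{\kappa_1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The surface $|x|=R_0t^\beta$ moves faster than sound, since $a_\pm<0$ there. So the solution equals the base flow outside it.

Rescale the initial time to $1$. Modify both the given state and the base state in $|x|\ge4R_0$ in the same way, so that they end with a physical vacuum at $|x|=5R_0$. By periodicity, the modified base states form a bounded, uniformly nondegenerate family in $C^{m_1}$. They therefore generate uniformly bounded solutions on a common interval $[1,1+\tau_0]$.

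Take $\tau_0$ small. By finite speed of propagation and uniqueness, the solution from the modified given state equals the modified base solution in $|x|\ge2R_0$. In $|x|\le3R_0$ it equals the given solution, or defines its continuation. Admissibility thus provides the hypotheses of Theorem \ref{ITthm} with a uniform $L$. So the solution continues, and $\sH$ grows by at most a fixed factor on $[1,1+\tau_0]$. Iterating gives the claim.

(ii) By the equations, the rescaled solution is bounded in $C^2$ in space and time. Extend it in $C^2$ to a thin collar of the vacuum. There $\bar h_-$ is comparable to the distance to the gas, while $\mathsf e_1$ and $\mathsf e_2$ are Lipschitz and vanish on the boundary. This gives \eqref{ref} in the collar, and we cut off as before.

(iii) Suppose $\|\bU-\bU'\|_{C^0}=\epsilon$. By the Lipschitz bounds and the physical vacuum condition, there is a ball of radius $\epsilon/C$ on which both rescaled enthalpies exceed $\epsilon/C$ and the two pairs $(h,u)$ differ by at least $\epsilon/C$. Hence $\epsilon^{C}\le Ct^{-C}\cE$. The embedding and the implicit function theorem give $\|\bU\|_{C^{m+1}}\le C\sH^C$. We conclude by interpolation.
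\end{proof}

Let $t_j=2^{-j}T_1$, with $T_1>0$ small. We define flows $S_j$, $j\ge0$, as follows. For $t\le t_j$, $S_j$ is the approximate solution $(h^N,u^N)$ restricted to $\{h^N>0\}$. For $t\ge t_j$, it is the exact solution starting from that state. Let $\bU_j$ and $\sH_j$ be the associated quantities. We show by induction that $S_j$ exists and is admissible up to time $T_1$, and that
\begin{equation}\label{cauchy}
\|\bU_j(t)-\bU_{j-1}(t)\|_{C^m}\le t_j^{2\lambda}\qquad\text{for }t_j\le t\le T_1,\quad j\ge1 .
\end{equation}

As long as $S_j$ is admissible, Lemma \ref{local} (i) gives $\sH_j+\sH_{j-1}\le C_Nt_j^{-C_1}$. We apply Lemma \ref{rel} to $S_j$, which conserves energy for $t\geq t_j$, with $S_{j-1}$ as the reference flow. On $[t_j,t_{j-1}]$ we get $\cE\le C_Nt_j^N$.

At time $t_{j-1}$ we switch to the extension from Lemma \ref{local} (ii). This changes $\cE$ by at most a factor $C_N$. Indeed, for both extensions $\bar h_-$ is comparable to the distance to the gas, and the velocities differ by at most a multiple of that distance. After time $t_{j-1}$ the defect is zero and the constant is $C_1$. Hence $\cE\le C_Nt_j^{N-C}$ on $[t_j,T_1]$, and Lemma \ref{local} (iii) yields
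\[
\|\bU_j-\bU_{j-1}\|_{C^m}\le C_Nt_j^{\kappa_1N-C_2}.
\]
Here $\kappa_1$ and $C_2$ do not depend on $N$.

We fix $N$ with $\kappa_1N-C_2\ge2\lambda+1$, and then take $T_1$ small. This gives \eqref{cauchy} as long as $S_j$ is admissible. Summing \eqref{cauchy} and using \eqref{Psij}, we see that $\bU_j$ stays within $C_NT_1$ of the base flow. So admissibility persists up to $T_1$, and the induction is complete. All constants are uniform in $A\in[0,1]$.

\subsection{Proof of Theorem \ref{main} (a)}
By \eqref{cauchy}, the $\bU_j$ converge in $C^m$, uniformly on $(0,T_1]$. The limit $\bU^A$ describes an admissible $C^m$ solution $(\rho^A,u^A)$, whose time regularity follows from the equations. It is irrotational because every $S_j$ is. Since $\bU_j(t)=\bU_{j-1}(t)$ for $t\le t_j$,
\begin{equation}\label{close}
\|\bU^A(t)-\bU_0(t)\|_{C^m}\le2t^{2\lambda}.
\end{equation}

The solution equals the base flow for $|x|\ge R_0t^\beta$. It therefore converges to $(\rho_0,u_0)$ pointwise in $x\ne0$ as $t\to0$. In the gas region, $h^A+|u^A|^2\le C|x|^{-2\alpha}$. Thus $\rho^A+\eta(\rho^A,u^A)\le C|x|^{-\alpha(\ell+2)}$, which is integrable near $0$. By dominated convergence, mass and energy are conserved up to $t=0$, and $M_{\rho^A,u^A}\in C([0,T_1];L^1_2)$.

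It remains to separate the solutions. Choose $(\sigma_0,z_0,\vartheta_0)$ with $z_0>0$, $X(\sigma_0,z_0)\ne0$, and $\nabla Y(\vartheta_0)\ne0$. We may assume that $X$ was normalized in \eqref{Psi1} so that $e^{\Lambda\sigma_0}X(\sigma_0,z_0)=1$. There are infinitely many $j\geq1$ with $\re e^{-jP\Lambda}\ge\frac12e^{-jP\lambda}$. Consider the corresponding points $(\sigma_0-jP,z_0,\vartheta_0)$. By \eqref{Psij} and \eqref{close}, the rescaled tangential velocities of the solutions with parameters $A$ and $A'$ differ there by at least
\[
|A-A'|\,t^\lambda/C-Ct^{2\lambda-2}.
\]
So if $A\ne A'$, the two solutions differ at arbitrarily small times. If they agreed at some $t>0$, then Lemmas \ref{rel} and \ref{local} (ii), applied after reversing time, would make them agree on $(0,t]$. This proves (a) on $(0,T_1]$. We set $T=T_1/2$.\qed

\section{Proof of Theorem \ref{main}: the hydrodynamic limit}\label{sec_b}

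We need a version of the dissipation estimates in \cite[Proposition 4.1]{BV05} and \cite{KS}. We include the short proof.

\begin{lemma}\label{diss}
Let $f=f(v)\ge0$ have finite mass and entropy, and write $\rho=\rho_f$, $u=u_f$, $M=M[f]$. Then
\[
\int_{\R^d}|f-M|\,dv\le C\rho^{1-\gamma/2}D_f^{1/2},\qquad\int_{\R^d}|v-u|^2|f-M|\,dv\le2D_f+C\rho^{\gamma/2}D_f^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf R=C\rho^\theta$ be the radius of the support of $M$. Suppose first that $\gamma<\frac{d+2}d$, and write $H=\frac12|v|^2f+\Phi(f)$. Then $\Phi'(M)=\frac12(\mathsf R^2-|v-u|^2)_+$. Since $f$ and $M$ have the same mass and momentum,
\[
D_f=\int_{\R^d}\Phi(f)-\Phi(M)-\Phi'(M)(f-M)+\tfrac12(|v-u|^2-\mathsf R^2)_+f\,dv .
\]
On the support of $M$, the first three terms together are at least $M^{2/n-1}(M-f)_+^2/C$. Also $\int_{M>0}M^{1-2/n}dv=C\rho/\mathsf R^2$. The Cauchy--Schwarz inequality gives $\int(M-f)_+dv\le C(\rho D_f)^{1/2}/\mathsf R$.

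If $\gamma=\frac{d+2}d$, then $D_f=\frac12\int\big||v-u|^2-\mathsf R^2\big||f-M|\,dv$ and $|f-M|\le1$. Hence $\int(M-f)_+dv\le C\rho a/\mathsf R^2+2D_f/a$ for every $a>0$. Optimizing in $a$ gives the same bound.

In both cases $\int|f-M|\,dv=2\int(M-f)_+dv$, and
\[
\int_{\R^d}|v-u|^2|f-M|\,dv\le2D_f+\mathsf R^2\int_{\R^d}|f-M|\,dv .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main} (b)}
Let $t_\e=\e^{\kappa_2}$, with $\kappa_2\in(0,1)$ to be chosen, and set
\[
f_0^{\e,A}=M_{\rho^A(t_\e),u^A(t_\e)}.
\]
By part (a), these data have the stated properties. Let $f^\e$ be an entropy solution with this datum. Its moments $(\rho^\e,u^\e)$ solve \eqref{Euler} with the additional stress
\[
\mathbb S=\int_{\R^d}(v-u^\e)\otimes(v-u^\e)(f^\e-M[f^\e])\,dv .
\]
Put $\mathcal D(t)=\int_\Omega D_{f^\e}\,dx$. Lemma \ref{diss} and the energy bound give $\int_\Omega|\mathbb S|\,dx\le C(\mathcal D+\mathcal D^{1/2})$.

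We apply Lemma \ref{rel}, taking as reference flow the extension of $(h^A,u^A)(t+t_\e)$ from Lemma \ref{local} (ii). Since $\cE(0)=0$, adding \eqref{ent} gives
\[
\cE(t)+\mathcal D(t)+\frac1\e\int_0^t\mathcal D\,dt'\le\int_0^t\frac C{t'+t_\e}\left(\cE+\mathcal D+\mathcal D^{1/2}\right)dt'
\]
for a.e. $t\le T$. As $\e\ll t_\e$, Young's inequality and Gr\"onwall's lemma yield
\begin{equation}\label{rate}
\esssup_{0\le t\le T}\,(\cE+\mathcal D)\le C\e t_\e^{-C}\le C\e^{1/2},
\end{equation}
provided $\kappa_2$ is small enough.

To deduce the convergence in $L^1_2$, take any $\e\to0$ and any times $t^\e\to t\in[0,T]$ at which \eqref{ent}, \eqref{rate}, and conservation of mass hold. We evaluate the kinetic quantities at $t^\e$, and write $M^A=M_{\rho^A(t),u^A(t)}$. By \eqref{rate}, along a subsequence,
\[
\rho^\e\to\rho^A(t)\ \text{ and }\ D_{f^\e}\to0\ \text{ a.e.},\qquad u^\e\to u^A(t)\ \text{ a.e. on }\{\rho^A(t)>0\}.
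\]
All total masses agree, so Scheff\'e's lemma gives $\rho^\e\to\rho^A(t)$ and $M[f^\e]\to M^A$ in $L^1$. By Lemma \ref{diss}, $\int|f^\e-M[f^\e]|\,dv\to0$ a.e., and this integral is at most $2\rho^\e$. Hence $f^\e\to M^A$ in $L^1$.

Finally, \eqref{ent} and conservation of energy give $\iint H(f^\e,v)\,dxdv\le\iint H(M^A,v)\,dxdv$. Applying Fatou's lemma to the second term of $H$, we get
\[
\limsup_{\e\to0}\iint|v|^2f^\e\,dxdv\le\iint|v|^2M^A\,dxdv .
\]
Therefore $f^\e\to M^A$ in $L^1_2$. Since the times $t^\e$ were arbitrary and $M_{\rho^A,u^A}$ is continuous in time, the convergence is uniform. This completes the proof.\qed

\appendix

\section{Proof of Lemma \ref{profile}}\label{app}

Set
\[
Z=\Sigma^2,\qquad\Theta=Z-w^2,\qquad E(U)=\ell(\Gamma U-1+w),\qquad B(U)=U(1-U)-wE .
\]
Then $E'=d$, and $B$ is a strictly convex quadratic polynomial. Stationary solutions of \eqref{Riem} correspond to orbits of
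\begin{equation}\label{ode}
\dot U=wU(1-U)-ZE=wB-E\Theta,\qquad\dot Z=2Z(\theta B-\Theta),\qquad\dot y=\Theta .
\end{equation}
Along these orbits,
\begin{equation}\label{thdot}
\dot\Theta=2(\theta Z+w^2)B-2(Z+wE)\Theta .
\end{equation}

\medskip
$\bullet$ \emph{The sonic point.} Let $U_*=1/\Gamma+\varsigma$ with $\varsigma>0$ small. Let $w_*$ be the positive root of $w^2+(\Gamma U_*-1)w=\theta U_*(1-U_*)$, and put $\beta=U_*+w_*$ and $Z_*=w_*^2$. Then $B(U_*)=0$, so $(U_*,Z_*)$ is an equilibrium. As $\varsigma\to0$,
\[
w_*\to\frac{\sqrt d\,\theta}\Gamma,\qquad\beta\to\frac{1+\sqrt d\,\theta}\Gamma<1,\qquad E(\beta)\to\sqrt d,\qquad\alpha(\ell+2)\to\frac{(d-\sqrt d)(1+2\theta)}{1+\sqrt d\,\theta}<d .
\]
Moreover,
\[
\theta B'(U_*)=\theta(1-2U_*)+\Gamma U_*-1+(1-d\theta)w_*>0 .
\]
Indeed, if $d\theta<1$, this tends to $\theta(1-d\theta)(\sqrt d-1)/\Gamma$. If $d\theta=1$, it equals $2(1-\theta)\varsigma$. In particular $B>0$ for $U>U_*$.

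In the variables $(U,\Theta)$, the Jacobian matrix at the equilibrium is
\[
\begin{pmatrix}wB'&-E\\2(1+\theta)w^2B'&-2w(w+E)\end{pmatrix}.
\]
Its determinant is $2w^2B'\Gamma\varsigma>0$. Its trace $w(1-2U-E-(d+2)w)$ is negative and stays away from zero. So the equilibrium is a stable node, with eigenvalues $\lambda_f<\lambda_s<0$ and $|\lambda_s|\le CB'\varsigma$. We choose $\varsigma$ so that $\lambda_f/\lambda_s$ exceeds $m_1+4$ and is not an integer.

The eigendirection of $\lambda_i$ has slope $d\Theta/dU=(wB'-\lambda_i)/E>0$. For the fast direction this slope tends to $2w(1+\theta)$, so that $dZ/dU>0$ along it. Along the slow direction,
\begin{equation}\label{slow}
\frac{d\Theta}{dy}=\lambda_s<0,\qquad\frac{dU}{dy}=\frac{E\lambda_s}{wB'-\lambda_s}=O(\varsigma).
\end{equation}
Finally, at the equilibrium $2\mu=2U-1+\ell\Gamma w+2w+\Gamma U-1\ge\ell\Gamma w\to\sqrt d$.

Write $\dot Z=2Z(\Xi(U)-Z)$, where $\Xi=w^2+\theta B$ is convex. We have $\Xi(U_*)=Z_*$, and
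\[
\frac{\Xi(\beta)}{Z_*}=\frac b{Z_*}\to(1+\sqrt d\,\theta)\Big(1-\frac1{\sqrt d}\Big)<1 .
\]
Therefore
\begin{equation}\label{Xi}
\Xi<Z_*\ \text{ on }(U_*,\beta],\qquad\Xi>Z_*\ \text{ on }(-\infty,U_*).
\end{equation}

\medskip
$\bullet$ \emph{The inner orbit.} The point $(\beta,0)$ is a saddle, with linearization $\dot w=-\beta(1-\beta)w+E(\beta)Z$, $\dot Z=2bZ$. Its stable manifold lies in $\{Z=0\}$. One branch of its unstable manifold enters the region
\[
\mathcal R_1=\{U_*<U<\beta,\ w^2<Z<Z_*\}.
\]
This region is forward invariant. Indeed, $\dot U<0$ on $U=\beta$, $\dot Z<0$ on $Z=Z_*$ by \eqref{Xi}, and $\dot\Theta>0$ on $\Theta=0$ by \eqref{thdot}. It contains no equilibrium, since $\dot Z=0$ implies $\dot U=(1-\Gamma U)B\ne0$. Its closure meets the stable manifold of the saddle only at the saddle itself.

By the Poincar\'e--Bendixson theorem, the unstable branch converges to the node. As $U>U_*$ and $Z<Z_*$ along it, it arrives in the slow direction. The variable $y$ increases over a finite interval, which we normalize to $(0,y_*)$. Near the saddle, $U$ is a smooth function of $Z$ and $dZ/dy\to2b$. This gives (i).

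\medskip
$\bullet$ \emph{The outer orbit.} Consider
\[
\mathcal R_2=\{U<\beta,\ 0<Z<\min(Z_*,w^2)\}.
\]
Near the node, the branch of the fast manifold with $U<U_*$ lies in $\mathcal R_2$. Take a point of $\mathcal R_2$ close to the node, in the sector between this branch and the arc $\{\Theta=0,\ U<U_*\}$. On that arc $\dot\Theta<0$ by \eqref{thdot}. So the forward orbit stays in the sector and reaches the node in the slow direction, with $\Theta<0$.

By \eqref{thdot} and \eqref{Xi}, the region $\mathcal R_2$ is backward invariant, and $\dot Z>0$ in it. The backward orbit is bounded, because $\dot U<0$ when $U$ is very negative. Its limit set therefore lies in $\{Z=0\}$. This set cannot contain the saddle, whose unstable manifold avoids $\overline{\mathcal R_2}$ except at the saddle itself. Hence the backward orbit converges to the origin, and $y\to\infty$ along it.

Near the origin, with $\zeta=e^{-y/\beta}$, the system \eqref{ode} reads
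\[
\zeta\pa_\zeta U=U+O(U^2+\Sigma^2),\qquad\zeta\pa_\zeta\Sigma=\Sigma\big(1+O(|U|+\Sigma^2)\big).
\]
This gives (iii).

\medskip
$\bullet$ \emph{Matching.} By Poincar\'e's theorem, the flow near the node is linear in suitable analytic coordinates $(x_1,x_2)$. The two orbits arrive from opposite sides, and are given by $x_2=C_\pm|x_1|^{\lambda_f/\lambda_s}$ for $\pm x_1>0$. Along their union, $dy/dx_1=\Theta/(\lambda_sx_1)$ is nonzero and of class $C^{m_1+3}$. Thus the two orbits join to a $C^{m_1+3}$ profile. Since $a_+=\Theta/(\Sigma+w)$, assertion (ii) and the smallness of $\bar R'(y_*)$ follow from \eqref{slow}.\qed

\end{document}
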